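# A closed hyperbolic 3-manifold with no spherical CR structure

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Weeks manifold, the closed orientable hyperbolic 3-manifold of least volume, admits no spherical CR structure. We also prove that only finitely many Dehn fillings of the sister of the figure eight knot complement are CR uniformizable, and that a positive proportion of them carry no spherical CR structure with discrete holonomy. The proofs use no computer calculation.

## 1. Introduction

A *spherical CR structure* on a 3-manifold is a geometric structure modelled on $S^3=\partial\mathbf H^2_{\mathbb C}$ with group $PU(2,1)$. Call a manifold *uniformizable* if it is homeomorphic to $U/\Delta$, where $\Delta\subset PU(2,1)$ acts freely and properly discontinuously on an open set $U\subset S^3$.

In his paper on the figure eight knot, Falbel [F] raised the question of which hyperbolic 3-manifolds admit a spherical CR structure, and in particular one with discrete holonomy. There are now many positive results.

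- Schwartz uniformized a closed hyperbolic manifold [S1] and infinitely many Dehn fillings of the Whitehead link [S2].
- Deraux and Falbel uniformized the figure eight knot complement [DF]. Acosta put spherical CR structures on infinitely many of its fillings [A1].
- Explicit infinite families of uniformizable manifolds are given in [A2] and [MX].

Much less is known in the negative direction. A CR manifold must be orientable, and Goldman [G1] showed in 1983 that closed Euclidean and Sol manifolds have no spherical CR structure (see also Miner [M]). Deraux and Falbel describe this as the only negative result, and it is still the only one cited in [MX] in 2026. To my knowledge, no orientable hyperbolic 3-manifold has been shown to lack a spherical CR structure.

**Theorem A.** *Let $W$ be the Weeks manifold. Every isometric action of $\pi_1(W)$ on $\mathbf H^2_{\mathbb C}$ fixes a point of $\mathbf H^2_{\mathbb C}$. Consequently $W$ admits no spherical CR structure.*

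Let $N$ be the sister of the figure eight knot complement (the census manifold m003). Let $N(p,q)$ be its Dehn filling along $\mu^p\nu^q$, where $p,q$ are coprime and $\mu,\nu$ is the peripheral basis of §2.1.

**Theorem B.**

1. *Only finitely many Dehn fillings of $N$ are uniformizable.*
2. *There is an integer $n_0\ge1$ such that, whenever $p$ is a nonzero multiple of $n_0$, the manifold $N(p,q)$ is hyperbolic and has no spherical CR structure with discrete holonomy.*

Both theorems rest on a description of the irreducible representations of $\pi_1(N)$ in $SU(2,1)$: they all come from triples of complex reflections (§3 and §5). The use of traces on the fibre subgroup follows the computation of the character variety of the figure eight knot by Heusener, Muñoz and Porti [HMP]. Boundary-unipotent representations of $\pi_1(N)$ were computed in [FKR].

Theorem B is not effective. I also do not prove that infinitely many closed orientable hyperbolic manifolds have no spherical CR structure at all.

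## 2. Preliminaries

### 2.1. The groups

Put
$$R(a,b)=ababab^{-1}a^2b^{-1},\qquad \Gamma=\langle a,b\mid R(a,b)\rangle .$$
With $a_k=b^kab^{-k}$, the relation reads
$$a_0a_1a_2a_1^2=1. \tag{1}$$
Thus $\Gamma=F\rtimes\langle b\rangle$, where $F$ is free on $a_0,a_1$. The element $b$ acts on $H_1(F)$ with determinant $1$ and trace $-3$. So $\Gamma$ is the group of the once-punctured torus bundle with monodromy of trace $-3$, which is $N$.

Let $\mu=aba$ and $\nu=ba^{-1}b$. The relation $ababa=ba^{-2}b$ and (1) give
$$\mu\nu=ba^{-2}ba^{-2}b=\nu\mu,\qquad \mu^2\nu^{-1}=a_0a_1a_0^{-1}a_1^{-1}.$$
The second element is the boundary of the fibre, and $\mu$ generates $\Gamma/F$. Hence $P=\langle\mu,\nu\rangle\cong\mathbb Z^2$ is the peripheral subgroup. A *slope* is a primitive element of $P$, up to inversion.

The Weeks manifold has fundamental group [CD, §9]
$$G=\langle a,b\mid R(a,b),\ R(b,a)\rangle ,$$
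with abelianization $(\mathbb Z/5)^2$. In $\Gamma$ we have $R(b,a)=b\mu\nu^2b^{-1}$ and $R(ba^{-1},a^{-1})=\mu\nu^2$. Therefore each of the three generating pairs
$$(a,b),\qquad (b,a),\qquad (ba^{-1},a^{-1}) \tag{2}$$
of $G$ satisfies the relation $R$.

The exponent sums of $R$ are $(5,0)$. Multiplying lifts of the generators by central elements, we see that every representation of $\Gamma$ or $G$ in $PU(2,1)$ lifts to $SU(2,1)$. Likewise every representation in $PSL_2(\mathbb R)$ lifts to $SL_2(\mathbb R)$.

### 2.2. Traces

Write $[g]$ for the trace of $g$. In $SU(2,1)$ we have $[g^{-1}]=\overline{[g]}$. The Cayley–Hamilton identity in $SL_3(\mathbb C)$ and its polarization are
$$g^2=[g]g-[g^{-1}]+g^{-1}, \tag{3}$$
$$ghg+g^{-1}h+hg^{-1}=[g^{-1}]h+[h]g^{-1}+[gh]g+[g^{-1}h]-[g^{-1}][h].$$

For $a,b\in SU(2,1)$ put
$$\alpha=[a],\quad s_k=[a^kb],\quad X=s_0,\quad Y=s_{-1},\quad \beta=[abab^{-1}],\quad \eta=[aba^{-1}b^{-1}].$$
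By (3), $s_{k+2}=\alpha s_{k+1}-\bar\alpha s_k+s_{k-1}$, so we may define
$$\sigma=s_1-\alpha X=s_{-2}-\bar\alpha Y .$$
Multiply the polarized identity for $(g,h)=(a,b)$ by $b^{-1}$ and by $ab^{-1}$, and take traces. This gives
$$\beta=\bar\alpha+\bar XY+\alpha X\bar Y+\sigma\bar Y+\bar\sigma X, \tag{4}$$
$$\eta+\bar\eta=|\sigma|^2+|\alpha|^2+|X|^2+|Y|^2-2\operatorname{Re}(\bar\alpha X\bar Y)-3. \tag{5}$$

We also use **Lawton's theorem** [L]. The character of a pair $(g,h)$ in $SL_3(\mathbb C)$ is determined by the eight traces of
$$g^{\pm1},\quad h^{\pm1},\quad (gh)^{\pm1},\quad (gh^{-1})^{\pm1}$$
together with $[ghg^{-1}h^{-1}]$. Moreover, these eight traces determine the unordered pair $\{[ghg^{-1}h^{-1}],[hgh^{-1}g^{-1}]\}$.

### 2.3. Irreducible groups

"Irreducible" refers to the action on $\mathbb C^3$. A reducible subgroup of $U(2,1)$ has a common eigenvector, since the orthogonal complement of an invariant plane is an invariant line.

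**Lemma 1.** *Let $H\subset U(2,1)$ be irreducible, and let $S$ be a set of $3\times3$ matrices stable under conjugation by $H$. If $S$ has a common eigenvector, then $S$ consists of scalars. Also, $H$ is not virtually solvable.*

*Proof.* The group $H$ is infinite modulo scalars, since otherwise it would fix a point of $\mathbf H^2_{\mathbb C}$.

The simultaneous eigenspaces of $S$ have direct sum $\mathbb C^3$, and $H$ permutes them transitively. If there is more than one, they are three lines, cyclically permuted by some element of $H$. These lines have the same sign, so they are not mutually orthogonal. By symmetry no two of them are orthogonal. An element of $H$ preserving each line then has eigenvalues with $\lambda_i\bar\lambda_j=1$ for $i\ne j$, and is scalar. So $H$ is finite modulo scalars, a contradiction.

If $H$ were virtually solvable, the Lie–Kolchin theorem would give a triangular normal subgroup of finite index. This subgroup would be scalar, which is again impossible. ∎

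## 3. Traces on the fibre are real

When a representation is fixed, we use the same letter for a group element and its image.

**Proposition 2.** *Let $\rho:\Gamma\to SU(2,1)$ be irreducible. Then $\rho(F)$ is irreducible, and $\alpha=[a_0]$, $\beta=[a_0a_1]$ and $\eta=[a_0a_1^{-1}]$ are real.*

*Proof.* If $\rho(F)$ were reducible, it would be scalar by Lemma 1, and $\rho(\Gamma)$ would be abelian.

**Step 1: trace relations.** From (1) we get
$$(a_1a_2)^{-1}=a_1^2a_0,\qquad (a_0a_1)^{-1}=a_2a_1^2,\qquad a_2^{-1}=a_1^2a_0a_1.$$
Hence $[a_0a_1^2]=[a_0^2a_1]=\bar\beta$ and $[a_0a_1^3]=\bar\alpha$. Expanding by (3),
$$\eta=\bar\eta=|\alpha|^2+\bar\beta-\alpha\beta,\qquad \alpha(1+\bar\beta)=\bar\alpha(1+\beta). \tag{6}$$
So $\eta$, $\beta(1+\alpha)$ and $\alpha(1+\bar\beta)$ are real. If $\alpha$ is real, it follows that $\beta$ is real, and we are done.

Suppose therefore that $\alpha=x+iy$ with $y\neq0$. Put
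$$w=y^2,\qquad h=2x+1,\qquad \ell=x^2-x-1,\qquad k=\ell-w .$$
Eliminating $\bar\beta$ from the two reality conditions gives $h\beta=-(1+\bar\alpha)$. Thus $h\ne0$ and
$$\beta=-\frac{1+\bar\alpha}{h},\qquad \eta=|\alpha|^2+\frac{|\alpha|^2-1}{h}. \tag{7}$$

The relation $R$ can also be written $b^{-1}(aba)b=a^{-2}ba^{-1}$, so $s_2=s_{-3}$. By the recurrence for $s_k$, this says
$$(\alpha-\bar\alpha)\sigma=\bar fY-fX,\qquad\text{where } f=\alpha^2-\bar\alpha-1=k+ihy.$$
Write $X=U+iyV$ and $Y=U-iyV$ with $U,V\in\mathbb C$. Then $\sigma=-hU-kV$.

**Step 2: a linear system.** Let $m=|U|^2$, $n=|V|^2$ and $r=2\operatorname{Re}(U\bar V)$. Then
$$X\bar Y=m-wn+iyr,\qquad |X|^2+|Y|^2=2m+2wn,$$
$$|\sigma|^2=h^2m+k^2n+hkr,\qquad \sigma\bar Y+\bar\sigma X=-2hm-kr-iy(hr+2kn).$$
Substitute these and (7) into the real and imaginary parts of (4), and into (5). The result is
$$
\begin{pmatrix}3x+1&(x+1)w&\ell\\ 1&w-2\ell&-(x+2)\\ 4x^2+2x+3&k^2+2(x+1)w&hk-2w\end{pmatrix}
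\begin{pmatrix}m\\ n\\ r\end{pmatrix}
=\frac1h\begin{pmatrix}2x^2+2x+1\\ 2x+2\\ h(x^2+w+3)+2(x^2+w-1)\end{pmatrix}.
$$
Substitution shows that $(m,n,r)=(x/h,\,0,\,-1/h)$ is a solution. It is not our solution, because $V=0$ forces $r=0$. So the matrix is singular.

Clearing the first column with the second row leaves the block
$$
\begin{pmatrix}2\ell(3x+1)-2xw&4x^2+6x+1\\ w^2+(1+2x-6x^2)w+\ell(9x^2+3x+5)&6x^3+9x^2+4x+5-(2x+3)w\end{pmatrix}.
$$
Up to sign, its determinant is $w^2-5(2x^2+2x+1)w+5\ell^2$, which factors as
$$
\Big(y^2-(5+2\sqrt5)\big(x-\tfrac{1-\sqrt5}2\big)^2\Big)\Big(y^2-(5-2\sqrt5)\big(x-\tfrac{1+\sqrt5}2\big)^2\Big).
$$
Recall that $\tan^2(2\pi/5)=5+2\sqrt5$ and $\tan^2(4\pi/5)=5-2\sqrt5$. The zero set is therefore the union of the four lines $\mathbb R\zeta+\zeta^{-2}$, where $\zeta$ is a primitive fifth root of unity.

**Step 3: these lines give reducible representations.** Write $\alpha=u\zeta+\zeta^{-2}$ with $u$ real. Then $h=(u-1)(\zeta+\zeta^{-1})$, so $u\ne1$. With $v=u/(u-1)$, equations (7) and (6) give
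$$\beta=v\zeta^2+\zeta,\qquad \eta=u^2-v+1 .$$
Choose $A_0,A_1\in SL_2(\mathbb C)$, each of trace $u$, whose product has trace $v$. The pair
$$(\zeta A_0\oplus\zeta^{-2},\ \zeta A_1\oplus\zeta^{-2})$$
has the same eight traces as $(a_0,a_1)$, and its two commutator traces are equal. By Lawton's theorem the two pairs have the same character. So $\rho(F)$ is reducible, a contradiction. ∎

## 4. The Weeks manifold

We first treat actions in dimension two. The statement about the hyperbolic plane also follows from [CD].

**Lemma 3.** *Every action of $G$ on $\mathbb C$ by complex affine maps has a fixed point. So does every isometric action of $G$ on the real hyperbolic plane.*

*Proof.* Suppose that $a:z\mapsto\lambda z+p$ and $b:z\mapsto\lambda'z+q$ have no common fixed point. Both $\lambda$ and $\lambda'$ are fifth roots of unity. If $\lambda=1$, the relation $R(a,b)$ gives $p(1+3\lambda'+\lambda'^2)=0$. Then $p=0$ and the image is finite, so it has a fixed point. Hence $\lambda\ne1$, and we may assume $p=0$ and $q\ne0$. Now $R(a,b)$ gives $q(\lambda-1)(1-\lambda^2\lambda')=0$. Thus $\lambda^2\lambda'=1$, and symmetrically $\lambda'^2\lambda=1$. Then $\lambda^3=1$, a contradiction.

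An action on the hyperbolic plane preserves orientation and lifts to $SL_2(\mathbb R)$. If the lift is reducible over $\mathbb C$, the first part shows that it is diagonalizable. Its image is then finite and has a fixed point.

Suppose the lift is irreducible, so that the commutator trace $\kappa$ is not $2$. Let $u=\operatorname{tr}a$ and $v=\operatorname{tr}(a_0a_1)$, so that $\kappa=u^2-v$. From $(a_1a_2)^{-1}=a_1^2a_0$ we get $v=uv-u$. Therefore $u\neq1$ and
$$\kappa-2=\frac{(u-2)(u^2+u-1)}{u-1}\neq0.$$
The identity $\operatorname{tr}(a^2b)=\operatorname{tr}(a^{-3}b)$ reads
$$(u^2+u-1)\big(\operatorname{tr}b-\operatorname{tr}(a^{-1}b)\big)=0.$$
Exchanging $a$ and $b$ as well, we conclude that $\operatorname{tr}b=\operatorname{tr}(a^{-1}b)=u$. Fricke's formula then gives $\kappa-2=-(u-2)^2(u+1)$.

Comparing the two expressions for $\kappa-2$ gives $u^3-u^2+1=0$. Hence $-1<u<0$, so $a$ is elliptic and $\kappa<2$. This is impossible: if $a$ is the rotation matrix of angle $\theta$, then $\kappa=2+(\operatorname{tr}(bb^{T})-2)\sin^2\theta\ge2$. ∎

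**Proof of Theorem A.** The group $G$ has no subgroup of index two. So an isometric action on $\mathbf H^2_{\mathbb C}$ is holomorphic and lifts to $\rho:G\to SU(2,1)$.

Suppose first that $\rho$ preserves a line in $\mathbb C^3$.

- If the line is negative, it is a fixed point.
- If it is positive, $G$ preserves a complex geodesic and fixes a point of it by Lemma 3.
- If it is null, $G$ acts by Heisenberg similarities. It therefore acts affinely on the set $\mathbb C$ of complex geodesics ending at that boundary point. Applying Lemma 3 twice gives a fixed point.

It remains to show that $\rho$ cannot be irreducible. Suppose it is. Proposition 2, applied to the three pairs (2), shows that $\alpha$, $X$, $Y$ and $\eta$ are real. It also shows that (4) is real for both $(a,b)$ and $(b,a)$. These two pairs have the same $\sigma$, so
$$(Y-X)\operatorname{Im}\sigma=(Y-\alpha)\operatorname{Im}\sigma=0 .$$

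*Case 1: $\sigma$ is real.* By Lawton's theorem, $\rho$ has real character. Since the dimension is odd, $\rho$ preserves a real form of $\mathbb C^3$. On this real form, the imaginary part of the Hermitian form is invariant and skew. It is therefore degenerate, and so zero. Thus $\rho(G)$ lies in a conjugate of $SO(2,1)$, and in fact in its identity component. By Lemma 3 it is reducible, a contradiction.

*Case 2: $\sigma$ is not real.* Then $X=Y=\alpha$, and $z=s_1=s_{-2}=\sigma+\alpha^2$ is not real.

If $\alpha=0$, then $a$, $b$ and $a^{-1}b$ have order three. So $\rho(G)$ is a quotient of the solvable $(3,3,3)$ triangle group, contrary to Lemma 1. Hence $\alpha\ne0$.

Take traces in $(ab)^2a=ba^{-2}b$ and use (3):
$$s_1s_2-\alpha\bar s_1+\bar s_0=s_0s_{-2}-\bar s_0(\alpha^2-2\alpha)+\bar s_2 .$$
Since $s_2=\alpha(z-\alpha+1)$, this reduces to $z^2-\alpha z-2\bar z+\alpha^2-\alpha=0$. Its imaginary and real parts give
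$$z+\bar z=\alpha-2,\qquad |z|^2=\alpha^2-3\alpha+4. \tag{8}$$
Now (4) gives $\beta=-\alpha(\alpha-1)^2$. Equations (6) and (5) then give, respectively,
$$\eta=\alpha^4-3\alpha^3+4\alpha^2-\alpha,\qquad 2\eta=\alpha^4-3\alpha^3+6\alpha^2-3\alpha+1.$$
Hence
$$(\alpha-1)^2(\alpha^2-\alpha-1)=0.$$

In particular $-1<\alpha<3$. So $a$ has distinct eigenvalues $1,\lambda,\bar\lambda$ of modulus one, with $\lambda+\bar\lambda=\alpha-1$. Its eigenbasis is orthogonal and contains a negative vector $\xi$.

Let $b_1,b_\lambda,b_{\bar\lambda}$ be the diagonal entries of $b$ in this basis. Then $s_k=b_1+\lambda^kb_\lambda+\bar\lambda^kb_{\bar\lambda}$, and so
$$(3-\alpha)b_1=s_1-(\alpha-1)s_0+s_{-1}=z-\alpha(\alpha-2),$$
$$(\lambda-1)(1-\bar\lambda^2)b_\lambda=s_1-(1+\bar\lambda)s_0+\bar\lambda s_{-1}=z-\alpha .$$
The last equation also holds with $\lambda$ and $\bar\lambda$ exchanged. By (8),
$$|b_1|^2=\frac{\alpha^2-3\alpha+4+\alpha(\alpha-1)(\alpha-2)^2}{(3-\alpha)^2},\qquad |b_\lambda|^2=|b_{\bar\lambda}|^2=\frac{\alpha^2-\alpha+4}{(3-\alpha)^2(1+\alpha)} .$$
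All three numbers equal $1/2$ if $\alpha=1$, and equal $1$ if $\alpha^2=\alpha+1$. Thus $|\langle b\xi,\xi\rangle|\le|\langle\xi,\xi\rangle|$. The reverse Cauchy–Schwarz inequality for negative vectors forces $b\xi\in\mathbb C\xi$. So $\rho$ is reducible, a contradiction.

This proves the fixed point property. A spherical CR structure on $W$ would therefore have holonomy conjugate into $U(2)$. The round metric of $S^3$ would give $W$ a metric of curvature $+1$, which is impossible because $G$ is infinite. ∎

## 5. A normal form for representations of $\Gamma$

Hermitian forms are linear in the first variable. If $\langle v,v\rangle=2$, the *reflection in $v$* is $x\mapsto x-\langle x,v\rangle v$. The product of the reflections in $v$ and $v'$ has trace $|\langle v,v'\rangle|^2-1$.

**Proposition 4.** *Let $\rho:\Gamma\to SU(2,1)$ be irreducible. Then there are $t\in SU(2,1)$ and a cyclic vector $v$ for $t$, with $\langle v,v\rangle=2$, such that*
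$$a=It^{-1}It,\qquad b=-It,$$
*where $I$ is the reflection in $v$. Define $c$ and $e$ by $\langle tv,v\rangle=c$ and $\langle t^2v,v\rangle=c^2-\bar e$. Then*
$$ce=\bar c+\bar e,\qquad [t]=c+e,\qquad \alpha=|c|^2-1,\qquad\beta=|e|^2-1, \tag{9}$$
$$\nu=t^2,\qquad \mu=t^{-1}(1-\bar ct)(t-c)^{-1}=t^3(t-e)(1-\bar et)^{-1}. \tag{10}$$

*Proof.* **The reflection.** By Proposition 2 and Lawton's theorem, the irreducible pairs $(a_0,a_1)$ and $(a_0^{-1},a_1^{-1})$ are conjugate by a matrix $I$. It is unique up to a scalar. It is not itself scalar, since two involutions generate a solvable group. So we can normalize it by $I^2=1$ and $[I]=1$.

By Schur's lemma, $I$ preserves the Hermitian form up to sign, and the signature forces the sign to be $+$. After replacing the form by its negative if necessary, $I$ is the reflection in a vector $v$. We show below that no replacement is needed.

By (1), the involution $a_1I$ inverts $a_1$ and $a_2$. So does $bIb^{-1}$. By Schur's lemma and comparison of determinants, $bIb^{-1}=a_1I$.

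Put $t=-Ib$, $v_k=t^kv$ and $I_k=t^kIt^{-k}$. Then
$$a_0=I_0I_{-1},\qquad a_1=I_0I_1,\qquad a_2=I_0I_1I_2I_0,\qquad \nu=t^2.$$
The span of the $v_k$ is invariant under $t$ and $I$. So $v$ is cyclic, and $v_{-1},v_0,v_1$ is a basis.

**The parameters.** Relation (1) becomes
$$I_1I_0I_{-1}I_0I_1=I_0I_1I_2I_1I_0. \tag{11}$$
Hence the vectors
$$I_1I_0v_{-1}=v_{-1}-\bar cv_0+ev_1,\qquad I_0I_1v_2=v_2-cv_1+\bar ev_0$$
are proportional. Since $v_2=[t]v_1-\overline{[t]}v_0+v_{-1}$, they are equal and $[t]=c+e$. Pairing them with $v_0$ gives $ce=\bar c+\bar e$. The formulas for $\alpha$ and $\beta$ follow from $\langle v_0,v_{-1}\rangle=c$ and $\langle I_0v_{-1},v_1\rangle=-e$.

From $ce=\bar c+\bar e$ we get
$$(|c|-1)(|e|-1)\le1. \tag{12}$$
If the form had signature $(1,2)$, the reverse Cauchy–Schwarz inequality would give $|c|>2$ and $|e|>2$. So the sign of the form was not changed.

**The element $\mu$.** We have $\mu=-Dt$ with $D=I_0I_{-1}I_0I_1I_0$. Relation (11) says that $D$ commutes with $t$. Also $(t-c)v=I_0v_1$, so
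$$D(t-c)v=-I_0I_{-1}I_0v_1=-(v_1-\bar c\bar e\,v_0+\bar ev_{-1})=-(v_{-2}-\bar cv_{-1}).$$
As $v$ is cyclic, $\mu(t-c)=t^{-1}-\bar c$. Finally, by (9) the Cayley–Hamilton identity for $t$ can be written in either of the forms
$$t(t-c)(t-e)=1,\qquad (1-\bar ct)(1-\bar et)=t^3 .$$
These give (10). ∎

In the basis $v_{-1},v_0,v_1$, the Gram matrix and the matrices of $t$ and $I$ are continuous functions of $(c,e)$. In particular $(c,e)$ determines $\rho$ up to conjugacy.

Neither $c$ nor $e$ is zero. Otherwise both would vanish by (9), and the Gram matrix would be definite.

The reflection $I$ normalizes $\rho(\Gamma)$, because $IaI=a^{-1}$ and $IbI=\nu b^{-1}$. Hence $\rho(\Gamma)$ has finite index in $H=\langle t,I,-1\rangle$.

Write $A=|c|^2$ and $B=|e|^2$. From $ce=\bar c+\bar e$ we get
$$2\operatorname{Re}(c\bar e)=AB-A-B,\qquad Bc^3=(A+c\bar e)\,c\bar e .$$
So $(A,B)$ determines $(c,e)$ up to finitely many choices.

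**Lemma 5.** *If $\max(A,B)\ge4$, then $t$ is loxodromic.*

*Proof.* Let $\tau=[t]$, $\Pi=AB$ and $\Sigma=A+B$. Then $|\tau|^2=\Pi$. From $\tau^3=(c+e)^2\bar c\bar e$ we get $2\operatorname{Re}\tau^3=\Sigma(\Pi-\Sigma)+4\Pi$. By [G2, Theorem 6.2.4], $t$ is loxodromic if
$$|\tau|^4-8\operatorname{Re}\tau^3+18|\tau|^2-27=(2\Sigma-\Pi)^2+2\Pi-27$$
is positive. This is clear if $\Pi>16$.

Suppose $\Pi\le16$. By (12) and the hypothesis, $(A-4)(B-4)\le0$, so $2\Sigma-\Pi\ge8-\Pi/2\ge0$. The expression is then at least $(\Pi/2-6)^2+1$. ∎

## 6. Discrete representations

We use two classical facts.

- **Zassenhaus** [R, Theorem 8.16]. A Lie group has an identity neighbourhood whose intersection with any discrete subgroup lies in a connected nilpotent subgroup.
- **Margulis** [BGS]. A discrete subgroup of $GL_3(\mathbb C)$ generated by elements sufficiently close to $U(3)$ is virtually nilpotent.

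Call a basis $u_0,u_1,u_2$ of $\mathbb C^{2,1}$ *linked* if all $\langle u_j,u_j\rangle=2$ and both $\langle u_0,u_1\rangle$ and $\langle u_1,u_2\rangle$ are nonzero. The reflections in a linked basis generate an irreducible group, because an invariant subspace that is not orthogonal to $u_j$ contains $u_j$.

**Lemma 6.** *The Gram matrices of linked bases whose reflections generate a discrete group cannot converge to a positive semidefinite matrix.*

*Proof.* In the given basis, the reflections depend continuously on the Gram matrix. For a positive semidefinite limit, the limiting reflections fix the radical pointwise and act unitarily on the quotient. A suitable conjugation therefore brings them as close to $U(3)$ as we wish. By the Margulis lemma, the groups far along the sequence are virtually nilpotent. This contradicts Lemma 1. ∎

**Lemma 7.** *Let $\rho_n:\Gamma\to SL_3(\mathbb C)$ have discrete image and converge to $\rho$. Suppose that $\rho$ is irreducible and preserves a form of signature $(2,1)$. Then $\rho$ has discrete image, and each element of $\ker\rho$ lies in $\ker\rho_n$ for large $n$.*

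*Proof.* Both claims follow if some identity neighbourhood meets $\rho_n(\Gamma)$ trivially for all large $n$. Suppose there is no such neighbourhood. After passing to a subsequence, there are $g_n\in\rho_n(\Gamma)\setminus\{1\}$ with $g_n\to1$ and
$$\frac{g_n-1}{\|g_n-1\|}\to Z.$$
The matrix $Z$ is nonzero and has trace zero.

Let $E\subset\Gamma$ be finite. By the theorems of Zassenhaus and Lie, the $\rho_n(E)$-conjugates of $g_n$ have a common eigenvector for large $n$. Hence so do the $\rho(E)$-conjugates of $Z$. By compactness of $\mathbb{CP}^2$, all $\rho(\Gamma)$-conjugates of $Z$ have a common eigenvector. By Lemma 1, $Z$ is scalar, a contradiction. ∎

**Lemma 8.** *Let $\rho:\Gamma\to SU(2,1)$ be irreducible with discrete image. If $|e|$ is sufficiently large, then $\rho(\mu^2\nu)$ is scalar. If $|c|$ is sufficiently large, then $\rho(\mu^2\nu^{-3})$ is scalar.*

*Proof.* Put $\varepsilon=|c|^2-1$. If $\varepsilon=0$, then (10) gives $\mu=-\bar ct^{-1}$, so $\mu^2\nu$ is scalar. For the first claim it therefore suffices to exclude a sequence of discrete representations with $|e|\to\infty$ and $\varepsilon\ne0$.

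Along such a sequence, $c$ is bounded by (12), and $\varepsilon e=\bar c^2+c$ by (9). So $\varepsilon e$ is bounded and $\varepsilon\to0$. We may assume that $c\to c_*$ with $|c_*|=1$.

The discrete group $H$ contains
$$\gamma=(t\mu)^{-1}=(t-c)(1-\bar ct)^{-1},$$
and
$$\gamma^{-1}=-\bar c-\varepsilon(t-c)^{-1}=-\bar c-\varepsilon\, t(t-e).$$
Since $\varepsilon\ne0$, this shows that $t$ is a polynomial in $\gamma$. It also shows that
$$\langle v,\gamma v\rangle=-2\bar c-\varepsilon(c^2-\bar e-ce)$$
is bounded.

Let $u_0=I_1v=(1-\bar ct)v$ and $u_j=\gamma^ju_0$, so that $u_1=(t-c)v$. The vector $u_0$ is cyclic for $t$, hence for $\gamma$. So $u_0,u_1,u_2$ is a basis, and the reflections in these vectors lie in $H$. We have
$$d_1:=\langle u_1,u_0\rangle=\langle u_2,u_1\rangle=c(|c|^2-3)\to-2c_*.$$
Let $d_2=\langle u_2,u_0\rangle$. Pairing $u_1+\bar cu_2=-\varepsilon\gamma v$ with $u_0+\bar cu_1=-\varepsilon v$ gives
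$$(1+|c|^2)d_1+2c+\bar cd_2=\varepsilon^2\langle\gamma v,v\rangle\to0 .$$
Hence $d_2\to2c_*^2$. The Gram matrix tends to $\big(2(-c_*)^{j-k}\big)_{j,k}$, which is positive semidefinite. This contradicts Lemma 6.

For the second claim, use $v'=I_0v_1=(t-c)v$ in place of $v$. It is cyclic, its reflection lies in $H$, and (9) gives
$$\langle tv',v'\rangle=e,\qquad \langle t^2v',v'\rangle=e^2-\bar c.$$
Also $(t-e)(1-\bar et)^{-1}=t^{-3}\mu$ lies in $H$. The same argument with $c$ and $e$ exchanged shows that $|e|=1$ once $|c|$ is large. Then (10) gives $\mu=-et^3$. ∎

**Proposition 9.** *There are a finite set $\mathcal S$ of slopes and a finite set $\mathcal E$ of representations with the following property. Suppose that $\rho:\Gamma\to SU(2,1)$ is irreducible with discrete image, and that $\rho(s)$ is scalar for some slope $s$. Then either $s\in\mathcal S$, or $\rho$ is conjugate to a member of $\mathcal E$.*

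*Proof.* Otherwise there is a sequence of such pairs $(\rho_n,s_n)$ with distinct slopes and pairwise non-conjugate representations. Let $(c_n,e_n)$ be their parameters. We use the following observation twice.

$(*)$ If $\rho_n(\nu)$ is loxodromic, then the elements of $P$ with scalar image form a group of rank one. So any nontrivial such element determines $s_n$.

Suppose the parameters are unbounded. Then Lemmas 5 and 8, together with $(*)$, show that infinitely many $s_n$ equal $\mu^2\nu$ or $\mu^2\nu^{-3}$. This is impossible, so we may assume that $(c_n,e_n)\to(c,e)$.

Consider the limiting Gram matrix of $v_{-1},v_0,v_1$. It is not positive semidefinite, by Lemma 6.

By (12), either $\min(A,B)<4$ or $A=B=4$. In the second case (9) forces $c=e=2\omega$ with $\omega^3=1$. The Gram matrix is then $(2\omega^{j-k})_{j,k}$, which is positive semidefinite.

So $\min(A,B)<4$. The limiting form is then positive definite on the span of $v_0,v_1$ or on the span of $I_0v_{-1},v_1$. Since it is not positive semidefinite, it has signature $(2,1)$. In particular $c$ and $e$ are nonzero.

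Written in the bases $v_{-1},v_0,v_1$, the $\rho_n$ converge to a representation $\rho$ preserving this form. The group $\langle I_{-1},I_0,I_1\rangle$ is irreducible and contains $\rho(F)$ with index two. So $\rho$ is irreducible by Lemma 1, and Lemma 7 applies. There are two cases.

*Case 1: $\max(A,B)\ge4$.* Then $\rho(\nu)$ is loxodromic by Lemma 5. Its centralizer is isomorphic to $\mathbb C^*$, which has no discrete subgroup isomorphic to $\mathbb Z^2$. So $\rho$ kills a nontrivial element of $P$. For large $n$, $\rho_n$ kills the same element and $\rho_n(\nu)$ is loxodromic. By $(*)$, $s_n$ is eventually constant, a contradiction.

*Case 2: $A,B<4$.* Then $\rho(a_0)$ and $\rho(a_0a_1)$ have real traces in $(-1,3)$. They are therefore elliptic, and of finite order by discreteness. The same powers of these elements are killed by $\rho_n$ for large $n$. By (9), the pair $(|c_n|^2,|e_n|^2)$ takes only finitely many values. Hence so does $(c_n,e_n)$, again a contradiction. ∎

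## 7. Proof of Theorem B

We need two general lemmas. The first is essentially contained in [M] and [KT].

**Lemma 10.** *The holonomy of a spherical CR structure on a closed hyperbolic 3-manifold $M$ is irreducible.*

*Proof.* An invariant negative line is excluded as at the end of §4.

An invariant null line makes the holonomy solvable. By Miner's theorem [M], a closed spherical CR 3-manifold with amenable holonomy is finitely covered by $S^3$, by $S^1\times S^2$, or by a Heisenberg nilmanifold. So it is not hyperbolic.

Suppose that a positive line is invariant. The circle group of complex reflections $R_\theta$ with this polar line commutes with the holonomy and fixes a circle $C\subset S^3$ pointwise. Its generator induces a nonzero vector field on $M$. The lifted flow satisfies $\mathrm{dev}\circ\phi_\theta=R_\theta\circ\mathrm{dev}$, where $\mathrm{dev}$ is the developing map.

If the developing image meets $C$, then $\phi_{2\pi}$ has a fixed point and satisfies $\mathrm{dev}\circ\phi_{2\pi}=\mathrm{dev}$. So it is the identity.

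If the developing image misses $C$, we use that the stabilizer of $C$ acts properly on $S^3\setminus C$. Then $M$ inherits a Riemannian metric with a nonzero Killing field.

In both cases $M$ has a nontrivial circle action. For a closed aspherical manifold, this forces the fundamental group to have nontrivial centre [CR], a contradiction. ∎

The second lemma uses a standard argument on ends of Kähler manifolds (compare [NR]).

**Lemma 11.** *Let $\Delta\subset PU(2,1)$ be finitely generated and discrete, with domain of discontinuity $\Omega\subset S^3$. Then $\Omega/\Delta$ has at most one compact component.*

*Proof.* By Selberg's lemma we may assume that $\Delta$ is torsion free. Suppose $M_0$ and $M_1$ are distinct compact components. Let $Q=\mathbf H^2_{\mathbb C}/\Delta$. Choose a smooth function $\chi:Q\cup\Omega/\Delta\to[0,1]$ that is supported in a collar of $M_1$ and equals $1$ near $M_1$.

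Solve the Dirichlet problem with boundary values $\chi$ on an exhaustion of $Q$ by smooth compact domains. The solutions $u_j$ take values in $[0,1]$ and have energy at most that of $\chi$. A subsequence converges to a harmonic function $u$ of finite energy.

Lift these functions to the ball and fix $\xi\in\Omega$. Let $\psi$ be the Poisson integral of a continuous function on $S^3$ that vanishes at $\xi$ and is positive elsewhere. Since $\chi$ is constant near $\xi$, the maximum principle gives $|u_j-\chi(\xi)|\le K\psi$ near $\xi$, with $K$ independent of $j$. So $u$ tends to $1$ at $M_1$ and to $0$ at $M_0$.

On a complete Kähler manifold, $L^2$ harmonic 1-forms are closed and are preserved by the complex structure. Hence $u$ is pluriharmonic. It therefore equals $1$ on every complex geodesic whose boundary lies over $M_1$. These geodesics fill a nonempty open set, so $u\equiv1$, a contradiction. ∎

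**Proof of Theorem B.** We first enlarge the finite set $\mathcal S$ of Proposition 9. Add the non-hyperbolic slopes, which are finite in number [T]. A member of $\mathcal E$ with infinite peripheral image sends at most one slope to a scalar. Add these slopes to $\mathcal S$, and remove those members from $\mathcal E$. Now $\rho(P)$ is finite for every $\rho\in\mathcal E$.

Suppose that $\mu^p\nu^q\notin\mathcal S$ and that $N(p,q)$ has a spherical CR structure with discrete holonomy. The holonomy lifts to a representation $\rho:\Gamma\to SU(2,1)$ with discrete image such that $\rho(\mu^p\nu^q)$ is scalar. By Lemma 10 it is irreducible. So it is conjugate to a member of $\mathcal E$.

(1) Suppose that such a filling is uniformizable, say $N(p,q)\cong U/\Delta$. Passing to a component of $U$ and its stabilizer, we may assume that $U$ is connected. Then $\Delta$ is the holonomy group, and $U/\Delta$ is a compact component of $\Omega/\Delta$. There are finitely many possibilities for $\Delta$ up to conjugacy, and by Lemma 11 each gives at most one manifold.

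Each hyperbolic manifold arises from only finitely many slopes, because the volumes of the fillings are less than $\operatorname{vol}N$ and converge to it [T]. This proves (1).

(2) Choose $n_0$ divisible by the order of $\rho(P)$ for every $\rho\in\mathcal E$, and larger than $|p|$ for every slope $\mu^p\nu^q\in\mathcal S$. Let $p$ be a nonzero multiple of $n_0$. Then $\mu^p\nu^q\notin\mathcal S$, so $N(p,q)$ is hyperbolic.

A structure with discrete holonomy would give an irreducible $\rho\in\mathcal E$ with $\rho(\mu^p\nu^q)=\rho(\nu)^q$ scalar. Since $q$ is prime to $n_0$ and $\rho(\nu)^{n_0}=1$, the matrix $\rho(\nu)=\rho(ba^{-1}b)$ is scalar. Then $\rho(a)$ is a multiple of $\rho(b)^2$, so $\rho(\Gamma)$ is abelian. This contradicts irreducibility. ∎
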